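\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\pr}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Maximal averages over hypersurfaces in $\R^4$]{Sharp maximal estimates for averages over degenerate hypersurfaces in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
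We prove the Stein--Iosevich--Sawyer conjecture in $\R^4$, the lowest dimension in which it was open: if the smooth densities on a smooth hypersurface have Fourier decay of order $\ga\leq 1/2$, then the maximal operator over its dilates is bounded on $L^p$ for $p>1/\ga$. For real analytic hypersurfaces of $\R^4$ whose tangent hyperplanes avoid the origin, we also prove the characterization of $L^p$ boundedness, $p>2$, conjectured by Iosevich and Sawyer. The main obstacle is that the phase may have an arbitrary singularity in three variables. Following an idea of Szeftel, we integrate by parts only in the dilation parameter, and we replace the stationary phase by inequalities on the size of the phase.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we prove sharp $L^p$ bounds, $p>2$, for the maximal operator over the dilates of a smooth hypersurface of $\R^4$. They settle the Stein--Iosevich--Sawyer conjecture in this dimension, as well as the Iosevich--Sawyer conjecture for real analytic hypersurfaces whose tangent hyperplanes avoid the origin. No convexity, nondegeneracy or normal form is assumed.

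Let us first describe the problem. Let $S$ be a smooth hypersurface of $\R^n$ with surface measure $\sigma$. A \emph{density} is a function $0\leq\rho\in C_c^\infty(S)$, and we set
\begin{equation}\label{defM}
\MM_\rho f(x)=\sup_{t>0}\left|\int_Sf(x-tx')\rho(x')d\sigma(x')\right|.
\end{equation}
For the sphere, $\MM_\rho$ is bounded on $L^p(\R^n)$ when $p>n/(n-1)$, by the theorems of Stein \cite{St} and Bourgain \cite{Bo}. For other hypersurfaces, the range of $p$ is tied to the decay estimate
\begin{equation}\label{decay}
|\widehat{\rho d\sigma}(\xi)|\leq C(1+|\xi|)^{-\ga}.
\end{equation}
If $\ga>1/2$, an $L^2$ argument gives boundedness for $p>1+1/(2\ga)$, see \cite{Gr}. That argument fails for $\ga\leq 1/2$, where one has the following two conjectures. The first is due to Stein for $\ga=1/2$ and to Iosevich and Sawyer for $\ga<1/2$. The second is due to Iosevich and Sawyer, who proved the necessity of the condition. See \cite{IS1} \cite{IS2}.

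\medskip

\noindent{\bf Conjecture A.} {\it If every density on $S$ satisfies \eqref{decay} with a given $0<\ga\leq 1/2$, then every $\MM_\rho$ is bounded on $L^p(\R^n)$ for $p>1/\ga$.}

\medskip

\noindent{\bf Conjecture B.} {\it Let $p>2$. Every $\MM_\rho$ is bounded on $L^p(\R^n)$ if and only if $d(\cdot,H)^{-1/p}\in L^1_{loc}(S)$ for each hyperplane $H$ which does not contain the origin.}

\medskip

Conjecture A was proved for $n=2$ by Iosevich \cite{Io} and for $n=3$ by Ikromov, Kempe and M\"uller \cite{IKM}. The latter also obtained Conjecture B for analytic surfaces of $\R^3$ whose tangent planes avoid the origin. For $n\geq 4$, sharp results are known under additional hypotheses, such as a nonvanishing principal curvature \cite{So}, convexity and finite line type \cite{IS2}, or conditions on the Newton polyhedron \cite{G1}. More recently, Oh \cite{Oh} proved Conjecture A for $\ga=1/2$ in all dimensions, and obtained boundedness for large $p$ when $\ga<1/2$. Ikromov and Toshpulatov \cite{IT} proved both conjectures in $\R^4$ for transversal graphs of polynomials whose Hessian determinant vanishes identically. The analogous problem for nondegenerate curves was solved by Gan, Oh and Shin \cite{GOS}.

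The proofs in \cite{IKM} and \cite{IT} rely on coordinates adapted to the Newton polyhedron. By an example of Varchenko \cite{Va}, a function of three variables need not have such coordinates. We therefore look for an argument which makes no use of the structure of the critical points of the phase.

Our starting point is Szeftel's proof \cite{Sz} of Strichartz estimates on a rough background. There the phase is too rough in the angular variable for the stationary phase method. Szeftel integrates by parts in the radial variable alone, and controls the resulting positive kernel by lower bounds on the phase. A by-product is that the amplitude only has to be bounded. For \eqref{defM}, the dilation parameter $t$ plays the role of the radial variable. Since bounded amplitudes are allowed, we may cut $S$ into cells $\Omega$ with sharp cutoffs. Interpolation between $L^2$ and $L^\infty$ on each cell\footnote{This step is in the spirit of the damping method of Sogge and Stein \cite{SS}, with a power of $\sigma(\Omega)$ as the damping factor.} then reduces Conjecture A to finding a small number of cells which satisfy, up to negligible losses,
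\begin{equation}\label{introkey}
\sigma(\{x\in\Omega\,:\,d(x,H)\leq\eta\})\les\eta^{\frac12}\sigma(\Omega)^{1-\frac{1}{2\ga}}\quad\textrm{for all hyperplanes }H.
\end{equation}

The inequality \eqref{introkey} is the main new point. The difficulty is that a cell may be a thin neighborhood of a twisted curve, with which hyperplanes have contact of order $3$ or $4$ instead of $2$. We show that such a cell can be thickened by a definite amount while staying close to a single hyperplane. The hypothesis, applied to the thickened cell, then forces $\sigma(\Omega)$ to be small, and in $\R^4$ this gain makes up for the higher order of contact.

\section{Assumptions on the hypersurface and main results}

From now on, $S$ is a smooth hypersurface of $\R^4$ and $0<\ga\leq1/2$.

\subsection{The slab condition}

\begin{definition}
An open subset $U$ of $S$ satisfies the slab condition with exponent $\ga$ if there is $C>0$ such that, for all hyperplanes $H$ and all $\delta>0$,
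\begin{equation}\label{slab}
\sigma(\{x\in U\,:\,d(x,H)\leq\delta\})\leq C\delta^\ga.
\end{equation}
\end{definition}

Let $x_0\in U$, and let $B(r)$ be the ball of radius $r$ about the origin of $\R^3$. Rotations commute with dilations, so we may assume that $S$ is parametrized near $x_0$ by
$$\Gamma(y)=x_0+(y,\phi(y)),\qquad \phi(0)=0,\quad\nabla\phi(0)=0,$$
with $\phi$ smooth near the closure of $B(r_0)$, $r_0\leq1$. Then \eqref{slab} implies
\begin{equation}\label{A0}
|\{y\in B(r_0)\,:\,|\phi(y)-\ell(y)|\leq\delta\}|\leq C\delta^\ga\quad\textrm{for all affine }\ell\textrm{ and all }\delta>0.
\end{equation}

\subsection{A coordinate system near a point of $S$}

We shall only use generic linear coordinates. Their properties are given by the next lemma, which is proved in Appendix \ref{app:coord}.

\begin{lemma}\label{lemma:coord}
Assume \eqref{A0}. After a rotation of $\R^3$, there are $0<r_1<r_0/4$, $c>0$ and integers $2\leq\nu\leq N_0$ such that the following holds for all $y\in B(2r_1)$.
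\begin{enumerate}
\item We have $\nu\leq3/\ga$ and $|\pr_1^\nu\phi(y)|\geq c$.
\item For every orthonormal basis $(e,e')$ of the $(y_1,y_2)$-plane and all $0<w\leq l\leq1$, there is $(i,j)$ with $2\leq i+j\leq N_0$ such that
$$|\pr_e^i\pr_{e'}^j\phi(y)|\geq c\quad\textrm{and}\quad w^il^j\geq(wl^2)^{1/\ga}.$$
\end{enumerate}
\end{lemma}

\subsection{Main results}

\begin{theorem}\label{mainth}
Let $S$ be a smooth hypersurface of $\R^4$, and let $U\subset S$ satisfy the slab condition with exponent $0<\ga\leq1/2$. Then $\MM_\rho$ is bounded on $L^p(\R^4)$ for every $p>1/\ga$ and every density $\rho$ supported in $U$.
\end{theorem}

\begin{corollary}\label{cor}
Assume that a density $\rho_0$ on $S$ satisfies \eqref{decay} with $0<\ga\leq1/2$. Then $\MM_\rho$ is bounded on $L^p(\R^4)$ for every $p>1/\ga$ and every density $\rho$ supported in $\{\rho_0>0\}$. In particular, Conjecture A holds for $n=4$.
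\end{corollary}

For analytic hypersurfaces, no uniformity in the hyperplane has to be assumed.

\begin{theorem}\label{analyticth}
Let $S$ be a real analytic hypersurface of $\R^4$ and let $2<p<\infty$. If $d(\cdot,H)^{-1/p}\in L^1_{loc}(S)$ for each affine tangent hyperplane $H$ of $S$, then every $\MM_\rho$ is bounded on $L^p(\R^4)$. If no affine tangent hyperplane contains the origin, the converse holds as well, and so Conjecture B holds for $S$.
\end{theorem}

\begin{remark}
If no affine tangent hyperplane contains the origin, Theorem \ref{mainth} is optimal up to the endpoint. Indeed, let $\MM_\rho$ be bounded on $L^p$, and let $H=\{e\cdot x=a\}$ with $|e|=1$ and $a\geq a_0>0$. Testing on the indicator function of $\{|x|\leq C,\,|e\cdot x|\leq2\delta\}$, with $t=e\cdot x/a\in[1,2]$, we find that the $\delta$-neighborhood of $H$ has $\rho d\sigma$-measure $O(\delta^{1/p})$. For small $a_0$, the hyperplanes with $0\leq a<a_0$ are uniformly transversal to $S$ on the support of $\rho$. Hence each set $\{\rho>c\}$, $c>0$, satisfies the slab condition with exponent $1/p$.
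\end{remark}

\begin{remark}
As in \cite{IKM}, the hypothesis bears on a neighborhood of the support of $\rho$. One may also read Conjecture A as a statement about a single density, whose decay could be helped by its zeros. We make no claim at such zeros, nor in dimensions $n\geq5$.
\end{remark}

Here is the plan. In section \ref{sec:main}, we reduce Theorem \ref{mainth} to a bound on a kernel $K$, and we deduce the other two results, using a stability statement in the analytic case. In section \ref{sec:kernel}, the bound on $K$ is derived from a precise form of \eqref{introkey}, which is established in sections \ref{sec:key} and \ref{sec:thick}. The stability statement is proved in section \ref{sec:stab}.

\section{Proof of Theorem \ref{mainth}, Corollary \ref{cor} and Theorem \ref{analyticth}}\label{sec:main}

We fix a small $\ep>0$ and denote the frequency by $\la$. The constants in $\les$, $\sim$ and $O(\cdot)$ may depend on $\Gamma$, $\ga$, $\ep$ and on fixed cutoffs and exponents, and $\la$ is assumed large in terms of these data. We write $X\lea Y$ if $X\les\la^{C\ep/\ga}Y$ with an absolute constant $C$.

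\subsection{Proof of Theorem \ref{mainth}}\label{sec:proofmain}

Assume \eqref{A0}, and choose coordinates as in Lemma \ref{lemma:coord}. For $\chi$ supported in $B(r_1)$, let
$$A^\chi_tf(x)=\int f(x-t\Gamma(y))\chi(y)dy.$$
Let $\Delta_\la$ be a Littlewood--Paley projection to $|\xi|\sim\la$. The main estimate is the following.

\begin{proposition}\label{prop:smoothing}
Let $p_0=1/\ga$, and let $\chi$ be measurable with $|\chi|\leq1$. Then
\begin{equation}\label{smoothing}
\norm{A_t^\chi\Delta_\la f}_{L^{p_0}([1,2]\times\R^4)}\lea\la^{-1/p_0}\norm{f}_{L^{p_0}}.
\end{equation}
\end{proposition}

We prove it in section \ref{sec:tts}. To remove the loss in \eqref{smoothing}, we use the following result.

\begin{theorem}[Oh {\cite[Theorem 1.3]{Oh}}]\label{th:oh}
Assume that one partial derivative of $\phi$ of order $\nu\geq2$ vanishes nowhere on the closure of $B(r_1)$. Let $\chi\in C_c^\infty(B(r_1))$, $\zeta\in C_c^\infty((1/2,4))$, $\max(4\nu-4,6)<q<\infty$ and $s<2/q$. Then $f\mapsto\zeta(t)A_t^\chi f(x)$ is bounded from $L^q(\R^4)$ to the Sobolev space $L^q_s(\R^5)$.
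\end{theorem}

In \cite{Oh}, this is stated for $r_1=1$, $x_0=0$ and $\chi\geq0$. The form above follows by a linear change of variables, the shear $x\mapsto x-tx_0$, and writing $\chi$ as a difference of nonnegative functions. Its hypothesis holds by Lemma \ref{lemma:coord}.

Let $p_0<p<\infty$ and $\chi\in C_c^\infty(B(r_1))$. We interpolate \eqref{smoothing} with Theorem \ref{th:oh}, used with some large $q>p$ and $s=3/(2q)$. For $\ep$ small enough, we get $\ep_0>0$ such that
$$\norm{A_t^\chi\Delta_\la f}_{L^p([1,2]\times\R^4)}\les\la^{-\frac1p-\ep_0}\norm{f}_{L^p}.$$
Since $\pr_tA_t^\chi=-\sum_iA_t^{\chi\Gamma_i}\pr_{x_i}$, the time derivative obeys the same bound with an extra factor $\la$. The inequality $\sup_{[1,2]}|F|^p\les\int_1^2(|F|^p+|F|^{p-1}|F'|)dt$ now gives
\begin{equation}\label{localmax}
\Big\|\sup_{1\leq t\leq2}|A_t^\chi\Delta_\la f|\Big\|_{L^p}\les\la^{-\ep_0}\norm{f}_{L^p},
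\end{equation}
which is trivial for bounded $\la\geq1$.

For $2^k\leq t\leq2^{k+1}$, the frequencies $|\xi|\les2^{-k}$ contribute at most a multiple of the Hardy--Littlewood maximal function $M_{HL}f$. Hence
$$\sup_{t>0}|A_t^\chi f|\les M_{HL}f+\sum_{j\geq0}\Big(\sum_{k\in\mathbb Z}\sup_{2^k\leq t\leq2^{k+1}}|A_t^\chi\Delta_{2^{j-k}}f|^p\Big)^{\frac1p}.$$
We rescale \eqref{localmax}, and use that $\sum_k\norm{\widetilde\Delta_{2^k}f}^p_{L^p}\les\norm{f}^p_{L^p}$ for $p\geq2$, where $\widetilde\Delta$ denotes a slightly wider projection. The term of index $j$ then has norm $O(2^{-j\ep_0}\norm{f}_{L^p})$, and the sum converges. Finally, $\MM_\rho f$ is dominated by finitely many maximal functions of this type applied to $|f|$. Theorem \ref{mainth} follows. Note that the slab condition was used only through \eqref{A0}.

\subsection{Proof of Corollary \ref{cor} and Theorem \ref{analyticth}}

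Let $\varphi\geq0$ be a Schwartz function with $\varphi\geq1$ on $[-1,1]$. For $|e|=1$ and $a\in\R$, Fourier inversion and \eqref{decay} give
$$\int_S\varphi\Big(\frac{e\cdot x-a}{\delta}\Big)\rho_0d\sigma\les\int_\R|\widehat\varphi(s)|\,|s/\delta|^{-\ga}ds\les\delta^\ga.$$
So $\{\rho_0>c\}$ satisfies the slab condition for each $c>0$, and Corollary \ref{cor} follows from Theorem \ref{mainth}.

Theorem \ref{analyticth} rests on the next proposition, proved in section \ref{sec:stab}. For small exponents, stability results of this kind are due to Greenblatt \cite{G2}, who pointed out that they link the two conjectures.

\begin{proposition}\label{prop:stab}
Let $\phi$ be real analytic near $0\in\R^3$, with $\phi(0)=0$ and $\nabla\phi(0)=0$. Assume that $|\phi|^{-\ga_0}$ is integrable near $0$ for some $0<\ga_0<1/2$. Then for each $0<\ga<\ga_0$, \eqref{A0} holds for some $r_0>0$.
\end{proposition}

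Under the hypothesis of Theorem \ref{analyticth}, at each $x_0\in S$ the function $|\phi|^{-1/p}$ is integrable near $0$. By resolution of singularities, local integrability of a negative power of an analytic function is an open condition on the exponent. So $|\phi|^{-\ga_0}$ is integrable near $0$ for some $1/p<\ga_0<1/2$. Proposition \ref{prop:stab} gives \eqref{A0} with some $\ga>1/p$, and section \ref{sec:proofmain} applies. The converse is the necessity part of Conjecture B, which is the theorem of Iosevich and Sawyer recalled in the introduction.

\subsection{Proof of Proposition \ref{prop:smoothing} (the $T^*T$ argument)}\label{sec:tts}

For a measurable set $\Omega$, let $T_\Omega f(t,x)=A_t^{\chi1_\Omega}\Delta_\la f(x)$ for $1\leq t\leq2$. Choose $0\leq\zeta\in C_c^\infty(\R)$ equal to $1$ on $[1,2]$. By Plancherel's theorem,
\begin{equation}\label{plancherel}
\norm{T_\Omega f}^2_{L^2}\les\sup_{|\xi|\sim\la}K(\xi)\,\norm{f}^2_{L^2},\qquad K(\xi)=\int\zeta(t)\Big|\int_\Omega e^{-it\xi\cdot\Gamma(y)}\chi(y)dy\Big|^2dt.
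\end{equation}

\begin{proposition}\label{prop:kernel}
Up to a set of measure $\lea\la^{-1}$, the ball $B(r_1)$ is covered by $\lea1$ disjoint sets $\Omega$, for each of which
\begin{equation}\label{estK}
K(\xi)\lea\la^{-1}|\Omega|^{2-\frac1\ga}\quad\textrm{for }|\xi|\sim\la.
\end{equation}
\end{proposition}

Section \ref{sec:kernel} is devoted to this proposition. Admitting it, $T_\Omega$ has norm $\lea\la^{-1/2}|\Omega|^{1-1/(2\ga)}$ on $L^2$, while its norm on $L^\infty$ is $\les|\Omega|$. By interpolation, its norm on $L^{p_0}$ is
$$\lea\big(\la^{-\frac12}|\Omega|^{1-\frac1{2\ga}}\big)^{2\ga}|\Omega|^{1-2\ga}=\la^{-\ga}.$$
The exceptional set contributes at most a multiple of its measure. Summing over $\Omega$ gives \eqref{smoothing}.

\section{Proof of Proposition \ref{prop:kernel} (bound on the kernel $K$)}\label{sec:kernel}

We expand the square in \eqref{plancherel} and integrate by parts twice in $t$. Since $|\chi|\leq1$, we obtain
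\begin{equation}\label{ibp}
K(\xi)\les\int_\Omega\int_\Omega\frac{dy\,dy'}{1+|\xi\cdot(\Gamma(y)-\Gamma(y'))|^2}.
\end{equation}

\begin{remark}
This is the counterpart of the kernel bound in \cite[Section 4]{Sz}. Nothing has been differentiated in $y$, so the shape of $\Omega$ is at our disposal. What remains is to show that the phase is rarely small on $\Omega$.
\end{remark}

\subsection{The key lemma}

We cover $B(r_1)$ by $O(\la^{3\ep})$ closed cubes $Q$ of side $\la^{-\ep}$ with disjoint interiors. Fix one of them. As in \cite{Oh}, we replace $\phi$ by its Taylor polynomial $P$ at the center of $Q$, of degree $D=\max(N_0,\lceil1/\ep\rceil)$. The coefficients of $P$ are $O(1)$, and
\begin{equation}\label{taylor}
|\phi-P|\les\la^{-1}\quad\textrm{within distance }O(\la^{-\ep})\textrm{ of }Q.
\end{equation}
For large $\la$, the conclusions of Lemma \ref{lemma:coord} hold for $P$ on $Q$, with $c/2$ in place of $c$.

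We say that a semialgebraic set or function has \emph{bounded complexity} if it is described by $O(1)$ polynomials of degree $O(1)$, with arbitrary coefficients. We use freely the Tarski--Seidenberg theorem, cell decomposition and semialgebraic choice, all of which preserve bounded complexity, see \cite{vdD}.

\begin{lemma}[Key lemma]\label{lemma:key}
Up to a set of measure $\lea\la^{-1}$, the cube $Q$ is the disjoint union of $\lea1$ semialgebraic sets $\Omega$ of bounded complexity, called cells, with the following property. For all affine $\ell$ and all $\eta\geq\la^{-1}$,
\begin{equation}\label{key}
|\{y\in\Omega\,:\,|P(y)-\ell(y)|\leq\eta\}|\lea\eta^{\frac12}|\Omega|^{1-\frac1{2\ga}}.
\end{equation}
\end{lemma}

The proof occupies section \ref{sec:key}. Note that $|\Omega|^{1-1/(2\ga)}\geq1$.

\subsection{A substitute for the volume}

The volume of a semialgebraic set need not depend semialgebraically on parameters. For a Borel set $E\subset[-1,1]^3$, we therefore let $v(E)$ be the supremum of the products $t_1t_2t_3$ with the following property: there is a set of $y_3$ of measure at least $t_3$, for each of which there is a set of $y_2$ of measure at least $t_2$, for each of which $\{y_1:y\in E\}$ has measure at least $t_1$. Then
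\begin{equation}\label{volume}
v(E)\leq|E|\les(\log\la)^2v(E)+\la^{-1}.
\end{equation}
The first inequality is Fubini's theorem. For the second, sort the pairs $(y_2,y_3)$ by the dyadic size of their fiber. Within each class, sort the values of $y_3$ by the dyadic size of the corresponding set of $y_2$. Sizes below $\la^{-1}$ contribute $O(\la^{-1})$ in total, and each of the $O(\log^2\la)$ other parts has measure at most $4v(E)$.

In a semialgebraic family of subsets of the line, each member is a union of a bounded number of intervals, so its length is a semialgebraic function of the parameters. Hence $v$ is semialgebraic along semialgebraic families. The same holds for globally subanalytic families.

\subsection{Proof of Proposition \ref{prop:kernel}}

We take the cells of all the cubes $Q$. Fix a cell $\Omega$ and $|\xi|\sim\la$, and set
$$\Phi(y)=\xi\cdot(y,P(y)),\qquad M=\la^{-\frac12}|\Omega|^{1-\frac1{2\ga}}\geq\la^{-\frac12}.$$
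For $\tau\in\R$ and $L\geq1$, we have
\begin{equation}\label{window}
|\{y\in\Omega\,:\,|\Phi(y)-\tau|\leq L\}|\lea ML^{\frac12}.
\end{equation}
If $|\xi_4|\gtrsim\la$, this is \eqref{key}. If $|\xi_4|/\la$ is small, one partial derivative of $\Phi$ has size $\gtrsim\la$ on $Q$, and the left-hand side is $\les\min(1,L/\la)\leq ML^{1/2}$.

Let $E_\tau=\{y\in\Omega:|\Phi(y)-\tau|\leq1\}$, which is empty unless $|\tau|\les\la$. By \eqref{taylor}, the phase in \eqref{ibp} equals $\Phi(y)-\Phi(y')+O(1)$. Young's inequality and \eqref{volume} then give
\begin{equation}\label{Kv}
K(\xi)\les\iint\frac{|E_\tau||E_{\tau'}|}{1+|\tau-\tau'|^2}d\tau d\tau'\les\int|E_\tau|^2d\tau\lea\la^{-1}+\int v(E_\tau)^2d\tau.
\end{equation}

For $s>0$, the set $\{\tau:v(E_\tau)>s\}$ has bounded complexity, so it is a union of $O(1)$ intervals.\footnote{Using tameness in the level $\tau$ in this way is a variant of the stationary set method of Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}.} Let $L$ be the length of one of them. If $L\geq1$, we integrate $|E_\tau|$ over it and get $sL\lea ML^{1/2}$ from \eqref{window}. If $L<1$, \eqref{window} gives $s\lea M$. In both cases $s^2L\lea M^2$. We sum over dyadic $s$ between $\la^{-1}$ and $1$, while smaller values of $v(E_\tau)$ contribute $O(\la^{-1})$ to the last integral in \eqref{Kv}. Thus $K(\xi)\lea M^2$, which is \eqref{estK}.

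\section{Proof of Lemma \ref{lemma:key} (sublevel sets in a cell)}\label{sec:key}

We shall often use that the supremum of a polynomial of degree at most $D$ on a unit interval or disc is comparable to its largest coefficient.

\subsection{Construction of the cells}

A function $g$ on an interval is \emph{steady} if it vanishes identically, or if it has a constant sign and $\sup|g|\les\inf|g|$. A \emph{band} of width $s$ is a set
$$\{(x,y)\,:\,x\in X,\ \alpha(x)<y<\widetilde\alpha(x)\},\qquad s\leq\widetilde\alpha-\alpha\leq2s.$$
The next lemma is proved in Appendix \ref{app:bands}.

\begin{lemma}\label{lemma:bands}
Let $Z\subset\R^m\times[-1,1]$ with $0\leq m\leq2$. Consider $O(1)$ functions $g$ on $Z$, and $O(1)$ families of seminorms $\norm{\cdot}_{x,y}$ indexed by $(x,y)\in Z$, each family being defined on a space of dimension $k+1\leq5$. Assume that these data are semialgebraic of bounded complexity.

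Then $Z$ contains $O(\log^2\la)$ disjoint bands, of bounded complexity and of widths at least $\la^{-1}$, which cover each fiber of $Z$ up to a set of measure $O(\la^{-1})$. On every interval $I$ contained in the fiber over $x$ of one of these bands, the following holds.
\begin{enumerate}
\item Each $g(x,\cdot)$ is $C^2$, and both $g(x,\cdot)$ and $\pr_y^2g(x,\cdot)$ are steady.
\item For each family of seminorms, each vector $\psi$ and each $F\subset I$ of positive measure,
\begin{equation}\label{remez}
\sup_{y\in I}\norm{\psi}_{x,y}\les\Big(\frac{|I|}{|F|}\Big)^k\sup_{y\in F}\norm{\psi}_{x,y}.
\end{equation}
\end{enumerate}
\end{lemma}

We apply this lemma three times. We write $z=y_3$, and we identify a linear combination of given functions with its vector of coefficients.

\medskip

\noindent{\bf The variable $y_1$.} We take $Z=Q$ and the seminorm $|\psi(y)|$ on the combinations of $P,1,y_1$, so that $k=2$. Fix one of the resulting bands. Let $s_1$ be its width and $\alpha(y_2,z)$ its lower boundary, and set
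$$Y(y_2,z)=(\alpha(y_2,z),y_2,z)\in Q.$$

\noindent{\bf The variable $y_2$.} We take for $Z$ the base of this band. The functions are $\alpha$ and $(\pr_1^iP)(Y)$ for $2\leq i\leq D$. The seminorms are $|\psi(Y)|$ on the combinations of $P,1,y_1,y_2$, for which $k=3$, and $|(\pr_1\psi)(Y)|$ on the combinations of $P,y_1$, for which $k=1$. Fix one of the resulting bands, with width $s_2$ and fibers $I(z)$. For $w>0$, we define the ribbon
$$R_w(z)=\{(y_1,y_2,z)\,:\,y_2\in I(z),\ |y_1-\alpha(y_2,z)|\leq w\}.$$

\noindent{\bf The variable $z$.} We take for $Z$ the base of the second band. For each dyadic $w\in[(2\la)^{-1},1]$, we apply the lemma with the function
\begin{equation}\label{flatness}
z\mapsto\inf_{\ell\textrm{ affine}}\ \sup_{R_w(z)}|P-\ell|
\end{equation}
and two seminorms. The first is $\sup_{R_w(z)}|\psi|$ on the combinations of $P,1,y_1,y_2,z$, for which $k=4$. The second is the oscillation $\osc_{R_w(z)}\psi$ on the combinations of $P,y_1,y_2$, for which $k=2$. We then pass to the common refinement of these $O(\log\la)$ families of intervals, which has $O(\log^3\la)$ members. Let $J$ be one of them and $s_3=|J|$.

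\medskip

The cell $\Omega$ is the part of the first band where $z\in J$ and $y_2\in I(z)$. It has bounded complexity, and $|\Omega|\sim s_1s_2s_3$. There are $O(\log^7\la)$ cells, and they cover $Q$ up to a set of measure $\lea\la^{-1}$.

\subsection{Thickening a ribbon}

The next lemma, proved in section \ref{sec:thick}, shows that the part of a planar sublevel set carried by a ribbon grows at least like the power $\ga/2$ of the level.

\begin{lemma}\label{lemma:thick}
Let $z\in J$, $0<w\leq1$, $0<\eta\leq\delta\leq1$ and $\beta=(\delta/\eta)^{\ga/2}$. Assume that $|P-\ell|\les\eta$ on $R_w(z)$ for some affine $\ell$. Then there is a set $R'$ in the plane $\{y_3=z\}$, within distance $O(\la^{-\ep})$ of $Q$, such that
\begin{equation}\label{thick1}
\mathrm{area}(R')\gtrsim\la^{-2\ep}\beta ws_2,\qquad\sup_{R'}|P-\ell|\les\delta,
\end{equation}
and such that every affine function $\ell'$ satisfies
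\begin{equation}\label{thick2}
\sup_{R'}|\ell'|\les\sup_{R_w(z)}|\ell'|+\beta\osc_{R_w(z)}\ell'.
\end{equation}
\end{lemma}

\subsection{Proof of \eqref{key}}

Let $\psi=P-\ell$ and $E=\{y\in\Omega:|\psi(y)|\leq\eta\}$. The estimate is trivial if $\eta\geq1$ or $|E|\les\eta$. So we assume that $\eta<1$ and $|E|\geq C\eta$ with $C$ large. If $|\nabla\ell|$ were large, one partial derivative of $\psi$ would have modulus at least $1$ on $Q$, which would give $|E|\leq2\eta$. As $E$ is not empty, all the coefficients of $\ell$ are therefore $O(1)$, and
\begin{equation}\label{bounded}
|\psi|\les1\quad\textrm{on bounded sets.}
\end{equation}

By \eqref{volume}, there are $K_1,K_2,K_3\geq1$ such that
\begin{equation}\label{EK}
|E|\lea\frac{|\Omega|}{K_1K_2K_3}
\end{equation}
and such that the following holds. There is $F_3\subset J$ of measure $\gtrsim s_3/K_3$. For each $z\in F_3$, there is $F_2(z)\subset I(z)$ of measure $\gtrsim s_2/K_2$. For each $y_2\in F_2(z)$, the fiber of $E$ over $(y_2,z)$ has measure $\gtrsim s_1/K_1$. We set
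$$\eta_1=\min(1,K_1^2\eta),\qquad\eta_2=\min(1,K_2^3\eta_1),\qquad\eta_3=\min(1,K_3^4\eta_2),$$
and we propagate the smallness of $\psi$ in one variable at a time.

\subsubsection{Propagation in $y_1$}

Let $z\in F_3$ and $y_2\in F_2(z)$. By \eqref{remez} with $k=2$ and by \eqref{bounded}, $|\psi|\les\eta_1$ on the whole fiber of $\Omega$ over $(y_2,z)$. Since $\psi$ is a polynomial,
\begin{equation}\label{step1}
s_1^i|(\pr_1^i\psi)(Y)|\les\eta_1\quad\textrm{for }0\leq i\leq D.
\end{equation}

\subsubsection{Propagation in $y_2$}

Let $z\in F_3$. We extend \eqref{step1} to all $y_2\in I(z)$, using \eqref{remez} with $k=3$ for $i=0$, \eqref{remez} with $k=1$ for $i=1$, and steadiness for $i\geq2$. This gives
\begin{equation}\label{step2}
|\psi(Y)|\les K_2^3\eta_1,\qquad s_1|(\pr_1\psi)(Y)|\les K_2\eta_1,\qquad s_1^i|(\pr_1^i\psi)(Y)|\les\eta_1\quad(i\geq2).
\end{equation}
Let $b=(\eta_2/\eta_1)^{\ga/3}$. Then $1\leq b\leq K_2$, and $b^\nu\leq\eta_2/\eta_1$ because $\nu\leq3/\ga$. Part (1) of Lemma \ref{lemma:coord} and \eqref{step2} give $s_1^\nu\les\eta_1$, hence $(bs_1)^\nu\les\eta_2\leq1$. We can thus choose a dyadic $w\in[(2\la)^{-1},1]$ with $w\sim bs_1$. We claim that
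\begin{equation}\label{step2bis}
\sup_{R_w(z)}|\psi|\les\eta_2\quad\textrm{for }z\in F_3.
\end{equation}

If $\eta_2=1$, this is \eqref{bounded}. Otherwise $\eta_2=K_2^3\eta_1$, and we expand $\psi$ in powers of $y_1-\alpha$. By \eqref{step2}, the terms of degree $0$ and $1$ are $\les K_2^3\eta_1+bK_2\eta_1\les\eta_2$. Those of degree $2\leq i\leq\nu$ are $\les b^\nu\eta_1\leq\eta_2$. Those of degree $i>\nu$ are $\les w^\nu\les\eta_2$, since $P$ has bounded coefficients. This proves \eqref{step2bis}.

\subsubsection{Propagation in $z$}

From \eqref{step2bis}, \eqref{remez} and the steadiness of \eqref{flatness}, we get for every $z\in J$ an affine function $\ell_z$ such that
$$\sup_{R_w(z)}|\psi|\les K_3^4\eta_2,\qquad\osc_{R_w(z)}\psi\les K_3^2\eta_2,\qquad\sup_{R_w(z)}|P-\ell_z|\les\eta_2.$$
The affine function $\ell_z-\ell=\psi-(P-\ell_z)$ then obeys the first two bounds as well.

We apply Lemma \ref{lemma:thick} to $\ell_z$, with the levels $\eta_2\leq\eta_3$. Here $\beta=(\eta_3/\eta_2)^{\ga/2}\leq K_3$. On the resulting set $R'$,
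$$|\psi|\leq|P-\ell_z|+|\ell_z-\ell|\les\eta_3+K_3^4\eta_2+\beta K_3^2\eta_2\les K_3^4\eta_2.$$
Combined with \eqref{bounded}, this gives $|\psi|\les\eta_3$ on $R'$. Since $\eta_3\geq\la^{-1}$, \eqref{taylor} gives $|\phi-\ell|\les\eta_3$ on $R'$.

\subsubsection{Conclusion}

For each $z\in J$, the slice at height $z$ of $\{y\in B(r_0):|\phi-\ell|\leq C\eta_3\}$ therefore has area $\gtrsim\la^{-2\ep}\beta bs_1s_2$. Integrating over $J$ and using \eqref{A0}, we find $\beta b|\Omega|\lea\eta_3^\ga$. By the definitions of $b$ and $\beta$, this reads
$$|\Omega|\lea\Big[\Big(\frac{\eta_3}{\eta_2}\Big)^{\frac12}\Big(\frac{\eta_2}{\eta_1}\Big)^{\frac23}\eta_1\Big]^\ga\leq(K_1^2K_2^2K_3^2\,\eta)^\ga.$$
Hence $(K_1K_2K_3)^{-1}\lea\eta^{1/2}|\Omega|^{-1/(2\ga)}$, and \eqref{key} follows from \eqref{EK}.

\begin{remark}
The dimension enters through Lemma \ref{lemma:coord} and through the last computation. A contact of order $k$ has to be paid for by thickening at the rate $(1-2/k)\ga$. We have used the rates $\ga/3$ for $k=3$ and $\ga/2$ for $k=4$.
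\end{remark}

\section{Proof of Lemma \ref{lemma:thick} (growth of planar sublevel sets)}\label{sec:thick}

We work in the plane $\{y_3=z\}$, drop $z$ from the notation, and let $\psi=P-\ell$. If $\EE$ is an ellipse centered in $Q$ with semi-axes $w_0\leq l_0\leq1$, part (2) of Lemma \ref{lemma:coord} gives
\begin{equation}\label{ellipse}
w_0l_0^2\les\Big(\sup_\EE|\psi|\Big)^\ga.
\end{equation}

By steadiness, there are numbers $\kappa\geq0$ and $a_i\geq0$ such that $|\alpha''|\sim\kappa$ and $|(\pr_1^i\psi)(Y)|\sim a_i$ on $I$, for $2\leq i\leq D$. We set $a_0=\eta$, $a_1=\eta/w$ and
$$N(r)=\max_{0\leq i\leq D}a_ir^i,\qquad\omega=\kappa|I|^2.$$
The hypothesis gives $w^i|(\pr_1^i\psi)(Y)|\les\eta$ for all $i$. Hence
\begin{equation}\label{N}
N(w)\sim\eta,\qquad\sup_{R_r}|\psi|\les N(r)\quad\textrm{for all }r>0.
\end{equation}
A second difference of $\alpha$ with step $|I|/4$ has size $\sim\omega$, and the graph of $\alpha$ lies in $Q$. So $\omega\les\la^{-\ep}$. The ribbon $R_r$ is curved when $r\ll\omega$, and it is essentially a parallelogram when $r\gtrsim\omega$.

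Let $m$ be the midpoint of $I$. For $r>0$ and $0<l<|I|/2$, we introduce the affine map
$$L_{r,l}(u_1,u_2)=\big(\alpha(m)+\alpha'(m)lu_2+ru_1,\ m+lu_2\big).$$
It sends the unit disc to an ellipse of area $\pi rl$, centered on the graph of $\alpha$ and contained in $R_{r+C\kappa l^2}$.

\subsection{Curved ribbons}

We first show that $\psi$ cannot vanish to an order larger than $2/\ga$ along a curved arc.

\begin{lemma}\label{lemma:order}
There is a constant $A=O(1)$ with the following property. Let $j>2/\ga$ and $0<r\leq\omega/A$, and assume that $N(s)=a_js^j$ for $r/A\leq s\leq Ar$. Then $N(r)\gtrsim1$.
\end{lemma}

\begin{proof}
In this proof, the implicit constants do not depend on $A>4$. Let $L=L_{r,l}$ with $l=(r/\kappa)^{1/2}\leq A^{-1/2}|I|$. For $y=L(u)$ and $|u|\leq1$, we have
$$y_1-\alpha(y_2)=rq(u),\qquad q(u)=u_1-g(u_2),$$
where $g(0)=g'(0)=0$, and $g''$ has a constant sign and size $\sim1$. The assumption on $N$ gives $a_ir^i\leq N(r)/A$ for $i\neq j$. As $j\geq2$, the polynomial $F=\psi\circ L/N(r)$ satisfies
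\begin{equation}\label{F}
F(u)=c(u_2)q(u)^j+O(1/A)\quad\textrm{for }|u|\leq1,\qquad|c(u_2)|\sim1.
\end{equation}

Let $e=(e_1,e_2)$ be a unit vector. We have $|q(e)+q(-e)|\gtrsim e_2^2$ and $|q(e)|\geq|e_1|-Ce_2^2$, so $\max|q(\pm e)|\gtrsim1$. For large $A$, the polynomial $t\mapsto F(te)$ thus has a coefficient of size $\gtrsim1$. On the other hand, \eqref{F} gives
$$|F(te)|\les|t|^n+1/A\quad\textrm{for }|t|\leq1,$$
with $n=j$ for every $e$, and with $n=2j$ for $e=(0,1)$. Restricting to $|t|\leq A^{-1/n}$, we see that the coefficients of degree less than $n$ are $O(A^{-1/n})$. So, for large $A$, some coefficient of degree $i\geq n$ has size $\gtrsim1$.

Let $L'$ be the linear part of $L$, and $w_0\leq l_0$ its singular values. They are at most $1$, because the image of the unit disc lies within $O(\omega)$ of $Q$. Since $P$ has bounded derivatives, the coefficient of $t^i$ in $F(te)$ is $O(|L'e|^i/N(r))$ for $i\geq2$. Choosing first $e$ with $|L'e|=w_0$, and then $e=(0,1)$, we obtain
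$$N(r)\les w_0^j,\qquad N(r)\les l_0^{2j}.$$
Together with \eqref{ellipse} and \eqref{F}, this gives $N(r)^{2/j}\les w_0l_0^2\les N(r)^\ga$. As $\ga>2/j$, we conclude that $N(r)\gtrsim1$.
\end{proof}

We deduce that
\begin{equation}\label{growth}
N(r)\les\eta\,(r/w)^{2/\ga}\quad\textrm{for }w\leq r\leq\min(\omega,\beta w).
\end{equation}
Indeed, $N$ is piecewise a monomial, with increasing exponents at most $D$. Let $r'\in[w,\infty]$ be the smallest number beyond which the exponent exceeds $2/\ga$. By \eqref{N}, the bound in \eqref{growth} holds whenever $w\leq r\les r'$. It therefore suffices to check that every $r\leq\min(\omega,\beta w)$ satisfies $r\les r'$.

Suppose that $r>A^{2D}r'$. Then $[r',A^{2D}r']$ contains an interval of ratio $A^2$ on which $N$ is a single monomial, and Lemma \ref{lemma:order} gives $N(r')\gtrsim1\geq\delta$. Hence $\eta(r'/w)^{2/\ga}\gtrsim\delta$, that is $r'\gtrsim\beta w\geq r$. This proves \eqref{growth}.

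\subsection{The case $\beta w\leq\omega$}

We take $R'=R_{\beta w}$, which lies within distance $\omega\les\la^{-\ep}$ of $Q$. Then \eqref{thick1} follows from \eqref{N} and \eqref{growth}. The estimate \eqref{thick2} holds because $w|\pr_1\ell'|\leq\osc_{R_w}\ell'$.

\subsection{The case $\beta w>\omega$}

Let
$$r=\max(w,\omega),\qquad\eta'=\eta\,(r/w)^{2/\ga}\leq\delta,\qquad\beta'=(\delta/\eta')^{\ga/2}=\beta w/r.$$
By \eqref{N} and \eqref{growth}, $N(r)\les\eta'$. Let $\EE$ be the image under $L_{r,|I|/4}$ of a disc about the origin. We choose the radius $\sim1$ and small enough for the semi-axes $w_0\leq l_0$ of $\EE$ to be at most $1$. Then $\EE\subset R_{Cr}$, its area is $\sim rs_2$, and $|\psi|\les\eta'$ on $\EE$.

Let $c_{ij}$ be the Taylor coefficients of $\psi$ at the center of $\EE$, in orthonormal coordinates along its axes. We have $|c_{ij}|w_0^il_0^j\les\eta'$ for all $(i,j)$, and $|c_{ij}|\les1$ for $i+j\geq2$. Choose $\theta\in[0,1]$ with $(\eta')^\theta=\delta$. A geometric mean of the two bounds gives
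\begin{equation}\label{convexity}
|c_{ij}|w_0^{\theta i}l_0^{\theta j}\les\delta\quad\textrm{for }i+j\geq2.
\end{equation}
By \eqref{ellipse}, $w_0l_0\leq(w_0l_0^2)^{1/2}\les(\eta')^{\ga/2}$, and so $(w_0l_0)^{\theta-1}\gtrsim\beta'$. We can therefore choose
$$1\leq\beta_1\leq w_0^{\theta-1},\qquad1\leq\beta_2\leq l_0^{\theta-1},\qquad\beta_1\beta_2\sim\beta'.$$

Let $\EE'$ be the ellipse with the same center and axes as $\EE$, and with semi-axes $\beta_1w_0\leq1$ and $\beta_2l_0\leq1$. Its area is $\sim\beta'rs_2=\beta ws_2$. On $\EE'$, the affine part of $\psi$ is $\les\beta'\eta'\leq\delta$, and the other terms are $\les\delta$ by \eqref{convexity}. The center of $\EE'$ belongs to $R_w$, and every affine $\ell'$ satisfies
$$\osc_{\EE'}\ell'\les\beta'\osc_{R_{Cr}}\ell'\les\beta'\,\frac rw\,\osc_{R_w}\ell'=\beta\osc_{R_w}\ell'.$$
We take for $R'$ the ellipse $\EE'$ shrunk about its center by the factor $\la^{-\ep}$. It has all the required properties, and Lemma \ref{lemma:thick} is proved.

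\section{Proof of Proposition \ref{prop:stab} (from one hyperplane to all)}\label{sec:stab}

We use the basic properties of globally subanalytic sets \cite{DM}. These include subanalytic choice, and the fact that a bounded subanalytic function of $\eta>0$ is a convergent Puiseux series near $0$.

Each point of $\{\nabla^2\phi=0\}$ close enough to $0$ is joined to $0$ by a piecewise $C^1$ arc in this set, so $\nabla\phi$ and $\phi$ vanish there. Hence there is a small closed ball such that, for every affine $\ell\neq0$, the function $\phi-\ell$ vanishes to order at most $2$ at each of its points. Since $\ga_0<1/2$, it follows that $|\phi-\ell|^{-\ga_0}$ is integrable on a fixed ball for every affine $\ell$. We work inside this ball.

Let $\ga_*$ be the supremum of the exponents for which \eqref{A0} holds with some $r_0>0$. Some directional derivative of $\phi$ of order at least $2$ is nonzero at $0$, so $\ga_*>0$ by van der Corput's sublevel set lemma. Assume for contradiction that $\ga_*<\ga_0$. We apply Lemmas \ref{lemma:coord} and \ref{lemma:key} with $\ga=\ga_*-\ep$. In this section, the constant $C$ in the definition of $\lea$ may depend on $\ga_*$, but not on $\ep$.

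\subsection{A family of extremal slabs}

Let $E(\ell,\eta)=\{y\in B(r_1):|\phi-\ell|\leq\eta\}$ for $\eta\leq1$. This set has measure $O(\eta)$ unless $\ell$ lies in a fixed closed ball $\mathcal L$ of affine functions. The function $\sup_{\ell\in\mathcal L}v(E(\ell,\eta))$ is positive and subanalytic, so it is comparable to a power of $\eta$ as $\eta\to0$. By \eqref{volume} and the definition of $\ga_*$, the exponent is at most $\ga_*$.

We can thus choose $\ell_\eta\in\mathcal L$, with coefficients which are Puiseux series in $\eta$, such that $E_\eta=E(\ell_\eta,\eta)$ satisfies
$$|E_\eta|\gtrsim\eta^{\ga_*}\quad\textrm{for all small }\eta.$$
Let $\ell_0$ be the limit of $\ell_\eta$ as $\eta\to0$.

\subsection{The extremal slabs overlap}

Let $\eta\in[1/\la,2/\la]$. Let $G$ be the union of the cells with $|\Omega|\leq\la^{-\ga_*+C_1\ep}$. For any other cell, \eqref{taylor} and \eqref{key} give
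$$|E_\eta\cap\Omega|\lea\la^{-\ga_*+\frac{\ep}{2\ga}-C_1\ep(\frac1{2\ga}-1)}.$$
Since $\ga<\ga_*<1/2$, we may fix $C_1$, depending only on $\ga_*$, so that these cells and the exceptional set carry less than half of $E_\eta$. Then
$$|E_\eta\cap G|\gtrsim\la^{-\ga_*},\qquad|G|\lea\la^{-\ga_*}.$$
Let $\mu(y)$ be the proportion of $\eta\in[1/\la,2/\la]$ for which $y\in E_\eta$. By Fubini's theorem, $\int_G\mu\gtrsim\la^{-\ga_*}$. As $\mu\leq1$, there is $G'\subset G$ such that
\begin{equation}\label{Gprime}
|G'|\gtrsim\la^{-\ga_*},\qquad\mu^{-1}\lea1\quad\textrm{on }G'.
\end{equation}

\subsection{Conclusion}

The functions $f(\eta)=\phi(y)-\ell_\eta(y)$ all lie in the space spanned by $1$ and the four coefficients of $\ell_\eta$. This space has a basis $f_0=1,f_1,\dots,f_k$, with $k\leq4$, whose leading terms are $\eta^{q_i}$ with $0=q_0<q_1<\dots<q_k$. As $\la\to\infty$, the functions $\la^{q_i}f_i(t/\la)$ converge in $C^5([1,2])$ to the functions $t^{q_i}$, whose Wronskian does not vanish. So for large $\la$, the function $F(t)=f(t/\la)$ satisfies
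$$\max_{j\leq4}|F^{(j)}(t)|\gtrsim\norm{F}_{C^5([1,2])}\gtrsim|f(0)|\quad\textrm{for all }t\in[1,2].$$

We split $[1,2]$ into $O(1)$ intervals, on each of which one fixed derivative is $\gtrsim|f(0)|$, and we apply van der Corput's sublevel set lemma. Since $|F|\leq2/\la$ on a set of measure $\mu(y)$, we obtain
$$|\phi(y)-\ell_0(y)|=|f(0)|\les\mu(y)^{-4}\la^{-1}\lea\la^{-1}\quad\textrm{for }y\in G'.$$
The integrability of $|\phi-\ell_0|^{-\ga_0}$ now gives $|G'|\lea\la^{-\ga_0}$. Comparing with \eqref{Gprime} and letting $\la\to\infty$, we find $\ga_0\leq\ga_*+C\ep$ with $C$ independent of $\ep$. This is absurd for small $\ep$, and Proposition \ref{prop:stab} follows.

\appendix

\section{Proof of Lemma \ref{lemma:coord}}\label{app:coord}

By \eqref{A0}, $|\phi|^{-\ga'}$ is integrable on $B(r_0)$ for all $0<\ga'<\ga$. In polar coordinates, the integral of a function $F\geq0$ over $\R^3$ is a constant multiple of the average of $\int_\Pi F(y)|y|dy$ over the planes $\Pi$ through $0$. So there is a plane $\Pi$ such that
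\begin{equation}\label{plane}
\int_{\Pi\cap B(r_0)}|\phi(y)|^{-\ga'}|y|dy<\infty\quad\textrm{for all rational }0<\ga'<\ga.
\end{equation}

Let $(e,e')$ be an orthonormal basis of $\Pi$. Let $\mathcal A$ be the set of minimal elements, for the product order, of $\{(i,j):\pr_e^i\pr_{e'}^j\phi(0)\neq0\}$. This set is finite, and $i+j\geq2$ on $\mathcal A$.

Let $t\geq1$, and let $n\geq0$ satisfy $n\leq ti+j$ for all $(i,j)\in\mathcal A$. By Taylor's formula, $|\phi|\leq Cl^n$ on the rectangle $\{ue+u'e':|u|\leq l^t,\,|u'|\leq l\}$ for small $l$. Then \eqref{plane} shows that $l^{t+2-n\ga'}$ stays bounded as $l\to0$, so $n\leq(t+2)/\ga$. Hence $\mathcal A$ contains a pair with $ti+j\leq(t+2)/\ga$. Writing $w=l^t$, and treating $l=1$ by continuity, we get
$$\max_{(i,j)\in\mathcal A}w^il^j\geq(wl^2)^{1/\ga}\quad\textrm{for }0<w\leq l\leq1.$$

The derivatives indexed by $\mathcal A$ stay away from zero at nearby points and for nearby bases. The orthonormal bases of $\Pi$ form a compact set, so part (2) follows once $\Pi$ is taken as the $(y_1,y_2)$-plane. The case $t=1$ shows that $\phi|_\Pi$ vanishes at $0$ to an order $\nu$ with $2\leq\nu\leq3/\ga$. Part (1) follows by choosing the $y_1$-axis in $\Pi$ outside the zero set of the leading form of $\phi|_\Pi$.

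\section{Proof of Lemma \ref{lemma:bands}}\label{app:bands}

We use the preparation theorem \cite[Theorem 2.1]{DS} in the following form. Given finitely many semialgebraic functions of $(x,y)\in\R^m\times\R$, there is a finite partition into semialgebraic cells, on each of which every one of the functions can be written as
\begin{equation}\label{prep}
a(x)|y-\theta(x)|^qu(x,y),\qquad\tfrac12\leq u\leq2.
\end{equation}
Here $q$ is rational, and the graph of $\theta$ does not meet the cell. Treating the coefficients of all the polynomials involved as additional variables $x$, we see that the number and complexity of the cells, and the exponents $q$, are bounded in terms of the complexity of the data.

By John's lemma and semialgebraic choice, a seminorm $\norm{\cdot}_{x,y}$ is comparable to the largest modulus of $k+1$ linear forms with semialgebraic coefficients. It is thus enough to obtain \eqref{remez} for $|f|$, where $f=\sum_{i=0}^kc_if_i(x,\cdot)$, the $f_i$ are given semialgebraic functions, and the $c_i$ are arbitrary constants.

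We follow P\'olya's factorization \cite{Po}. We cut $Z$ into cells on which the $f_i$ are $C^1$ in $y$, and on which $f_0$ vanishes either identically or nowhere. In the first case, we delete $f_0$ and start again. In the second, we set $g_0=f_0$ and repeat the procedure with the $k$ functions $\pr_y(f_i/f_0)$, $i\geq1$. On each final cell, either every $f$ vanishes, or we have nowhere vanishing functions $g_0,\dots,g_n$, with $n\leq k$, such that for every $f$ the functions
\begin{equation}\label{polya}
u_0=f/g_0,\qquad u_{i+1}=(\pr_yu_i)/g_{i+1}\quad(0\leq i<n)
\end{equation}
satisfy $\pr_yu_n=0$.

We cut further, so that the given functions $g$ are $C^2$ in $y$, and so that all the functions $g$, $\pr_y^2g$ and $g_i$ have the form \eqref{prep}. Cells which are graphs over $x$ are discarded. We divide each fiber of the other cells into Whitney intervals, by repeated halving towards both endpoints. On such an interval, $|y-\theta(x)|$ varies by a factor at most $2$, so all the prepared functions are steady. We discard the intervals shorter than $\la^{-1}$, whose total length in a fiber is $O(\la^{-1})$. Sorting the others by their position in the Whitney decomposition and by their dyadic length produces $O(\log^2\la)$ bands of bounded complexity. They satisfy part (1).

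It remains to check \eqref{remez}. After rescaling $y$ and multiplying the $g_i$ by constants, we may assume that $I=(0,1)$ and $|g_i|\sim1$. Let $\tau=|F|$, and assume that $|f|\leq1$ on $F$. The set $F$ contains $2^n$ points at mutual distances $\gtrsim\tau$. We group them in consecutive pairs and apply the mean value theorem. By \eqref{polya}, this gives $2^{n-1}$ points, still at mutual distances $\gtrsim\tau$, at which $|u_1|\les\tau^{-1}$. Iterating, we find for each $i\leq n$ a point at which $|u_i|\les\tau^{-i}$. Since $u_n$ is constant, integrating \eqref{polya} from $i=n-1$ down to $i=0$ gives $|f|\les\tau^{-n}\leq\tau^{-k}$ on $I$, as required.

\end{document}
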